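\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nil}{A^{\mathrm{nil}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Periodic and asymptotic orbits near an equilibrium]{Periodic and asymptotic orbits of analytic dynamical systems near a resonant equilibrium}
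\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at an isolated equilibrium of a real analytic vector field, every pair of non-zero purely imaginary eigenvalues gives rise either to a one-parameter family of periodic orbits or to an orbit asymptotic to the equilibrium. No non-resonance, definiteness or integrability condition is imposed. In particular, the conclusion of Lyapunov's center theorem holds at every stable isolated equilibrium of an analytic Hamiltonian, volume-preserving or reversible system. For systems with a Morse first integral, which may be indefinite, we also compute the index of the periodic orbits on each level, in the spirit of the Weinstein--Moser theorem. The alternative fails in the smooth category. The proofs combine the toric approach to normal forms with a topological argument and the transfer principle for Hardy fields.
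\end{abstract}

\subjclass{37G05, 34C25, 37J46, 34D20}
\keywords{normal form, torus action, Lyapunov center theorem, asymptotic orbit, Hardy field}

\maketitle

\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

Suppose that an analytic Hamiltonian vector field has simple eigenvalues $\pm i\omega\neq0$ at an equilibrium $O$, and that no other eigenvalue is an integer multiple of $i\omega$. Lyapunov's center theorem \cite{Lyapunov} then gives a family of periodic orbits which shrink to $O$ and whose periods tend to $2\pi/\omega$. There is an analogous theorem for reversible systems \cite{Devaney}. Weinstein \cite{Weinstein} and Moser \cite{Moser} replaced the non-resonance condition by the definiteness of the Hamiltonian, or of some other first integral. For an indefinite Hamiltonian, periodic orbits are known to exist when the quadratic part has non-zero signature on a resonant eigenspace; see \cite{FR,DR}.

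Some hypothesis is needed, since Moser found an elliptic equilibrium with no periodic orbit at all (Example \ref{ex:Moser}). In his example, however, there are orbits which tend to $O$. The same thing happens in the plane, where an analytic equilibrium with non-zero imaginary eigenvalues is either a center or a focus. In this paper we show that this alternative holds in every dimension and for every resonance.

\medskip

The question is a basic one for normal form theory. In the toric approach of Zung \cite{Zung}, extended by Jiang, Ratiu and Zung \cite{JRZ} to systems with a singular underlying geometric structure, a vector field is normalized by linearizing its associated torus action. Small periodic orbits correspond to relative equilibria of the normal form. The torus action is analytic for integrable systems, but in general it is only formal \cite{Siegel}, and one wants to know what it implies about the actual orbits. The usual answers require the first terms of the normal form to be non-degenerate; see, e.g., \cite{KF} for asymptotic orbits. We make no assumption on these terms.

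Throughout, $X$ is a real analytic vector field on $(\RR^n,O)$ with $X(O)=0$, flow $\phi^t$ and linear part $A$. A number $T>0$ is a \textit{\textbf{linear period}} if $A$ has a non-zero eigenvalue in $(2\pi i/T)\ZZ$. We denote by $W_T\subset\RR^n$ the real generalized eigenspace of all the eigenvalues in $(2\pi i/T)\ZZ$, zero included.

\begin{definition}
i) A \textit{\textbf{Lyapunov family}} of limit period $T$ is a germ of an analytic curve $(x(s),\tau(s))$, $s\geq0$, starting at $(O,T)$, such that $\phi^{\tau(s)}(x(s))=x(s)$ and $X(x(s))\neq0$ for $s>0$. The period $\tau(s)$ need not be minimal.

ii) A non-constant orbit $x(t)$ is \textit{\textbf{incoming}} (resp.\ \textit{\textbf{outgoing}}) if it tends to $O$ as $t\to+\infty$ (resp.\ $t\to-\infty$). It is \textit{tangent} to a subspace $W$ if $\operatorname{dist}(x(t),W)=o(|x(t)|)$ in this limit.
\end{definition}

\begin{theorem}\label{thm:main}
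Let $O$ be an isolated zero of a real analytic vector field $X$, and let $T$ be a linear period. Then $X$ has a Lyapunov family of limit period $T$, or an incoming or outgoing orbit tangent to $W_T$.
\end{theorem}

An eigenvalue off the imaginary axis always gives an asymptotic orbit. Hence every isolated equilibrium of positive toric degree, i.e., with non-nilpotent linear part, has an asymptotic orbit or a Lyapunov family. Instability alone does not produce asymptotic orbits \cite{KT}. On the other hand, stability together with an invariant geometric structure excludes them, and we obtain a center theorem with no condition on the other eigenvalues.

\begin{corollary}\label{cor:stable}
Let $O$ be an isolated and Lyapunov stable zero of a real analytic vector field $X$. Assume that $X$ is reversible, or that it preserves a possibly singular volume form, i.e., an analytic $n$-form $\Omega\not\equiv0$. Then for every eigenvalue $i\omega$ of $A$ with $\omega>0$ there is a Lyapunov family of limit period $2\pi/\omega$. This applies in particular to Hamiltonian systems.
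\end{corollary}

When there is a first integral, we can say on which levels the periodic orbits lie, and we can count them by means of the Fuller index (Subsection \ref{sub:Fuller}).

\begin{theorem}\label{thm:integral}
Assume that $A$ is invertible and that $X$ has an analytic first integral $H$, with $H(O)=0$, for which $O$ is a non-degenerate critical point. Let $T$ be a linear period. For $j\geq1$, let $(2p_j,2q_j)$ be the signature of the Hessian of $H$ on the real generalized eigenspace of $\pm2\pi ij/T$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] $X$ has both an incoming and an outgoing orbit;
\item[(b)] the level $\{H=0\}$ contains a Lyapunov family of limit period $T$;
\item[(c)] for small $h\neq0$, the periodic orbits on $\{H=h\}$ which are close to $O$ and have a period close to $T$ form a compact set, of Fuller index
\[
\sum_{j\geq1}\frac{p_j}{j}\quad\text{if }h>0,\qquad\qquad \sum_{j\geq1}\frac{q_j}{j}\quad\text{if }h<0.
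\]
\end{itemize}
\end{theorem}

Call a periodic orbit on a level of $H$ \textit{non-degenerate} if no multiplier of its Poincar\'e map within the level is a root of unity.

\begin{corollary}\label{cor:count}
Let $X$ and $H$ be as in Theorem \ref{thm:integral}, and let $(2p,2q)$ be the signature of the Hessian of $H$. Assume that $O$ is Lyapunov stable, or merely that {\rm(a)} fails, and that $\{H=0\}$ contains no Lyapunov family. If $p>0$, then every level $\{H=h\}$ with $h>0$ small carries a periodic orbit close to $O$. It carries at least $p$ of them if they are all non-degenerate. The same holds for $h<0$, with $q$ in place of $p$.
\end{corollary}

For a Hamiltonian system, $p+q$ is the number of degrees of freedom. If $H$ is definite, then (a) and (b) are impossible and we recover the existence of a periodic orbit on each level \cite{Weinstein,Moser}; for the use of the Fuller index in such problems see \cite{CM}. Unlike Weinstein's count for definite Hamiltonians, ours requires non-degeneracy. For general first integrals this cannot be avoided (Example \ref{ex:one}).

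\medskip

The proofs go as follows.

$\bullet$ If there is no Lyapunov family, a \L ojasiewicz inequality shows that a truncated normal form has no relative equilibria on $W_T$, where the associated torus action provides a circle symmetry.

$\bullet$ The reduced vector field must then be ``radial'' at some point, for topological reasons. We choose the radial directions so that l'H\^opital's rule holds for any given finite set of invariant functions. Letting this set grow, we obtain an asymptotic solution in an abstract ordered differential field.

$\bullet$ The transfer principle of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH,ADH2} turns it into a non-oscillating solution of the truncated normal form in a rotating frame.

$\bullet$ The linearized equation along this solution can be solved with a loss which does not depend on the order of truncation. Hence the solution persists for $X$.

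Index arguments for asymptotic orbits go back to Brunella \cite{Brunella}, who desingularizes vector fields in dimension three; we only need to desingularize functions. For the link between non-oscillating orbits and valuations see Cano, Moussu and Rolin \cite{CMR}. The last step is related to the realization of formal invariant curves by Le Gal and Sanz S\'anchez \cite{LS}, and to van der Hoeven's inversion of differential operators by factorization \cite{vdH}.

\medskip

Section \ref{sec:prelim} collects the tools. Section \ref{sec:circle} treats polynomial systems with a circle symmetry, and Section \ref{sec:persist} the passage from the normal form to $X$. Theorem \ref{thm:main} is proved in Section \ref{sec:isolated} and Theorem \ref{thm:integral} in Section \ref{sec:integral}, each with its corollary. Section \ref{sec:examples} shows that the hypotheses and the alternatives are needed.

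\section{Preliminaries}\label{sec:prelim}

\subsection{Associated torus actions and truncated normal forms}

Let $A=S+\nil$ be the Jordan decomposition. Let $J$ be the real matrix which acts as $i\im\gamma$ on the eigenspace of $S$ of eigenvalue $\gamma$. We fix an inner product for which $J$ is skew-symmetric, and we identify matrices with linear vector fields. For a given linear period $T$ we write
\[
W=W_T=\ker(e^{TS}-1).
\]
On $W$ we have $S=J$, and $e^{\theta J}$ defines a non-trivial action of the circle $\RR/T\ZZ$. Put $W_0=\ker(J|_W)$ and $W_1=J(W)$, so that $W=W_0\oplus W_1$.

\begin{lemma}\label{lem:NF}
For every $N$ there is an analytic change of coordinates, tangent to the identity, after which
\[
X=J+Y+R,\qquad R=O(|x|^{N+1}),
\]
where $Y$ is a polynomial vector field which commutes with $S$ and $J$. In particular $Y$ is tangent to $W$. If $X$ has a first integral $H$ which is a quadratic form, we can keep the expression of $H$ and have $J(H)=Y(H)=0$.
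\end{lemma}

\begin{proof}
The first statement is the Poincar\'e--Dulac theorem at order $N$. A monomial vector field which commutes with $S$ also commutes with $J$, as one sees by taking the imaginary part of the resonance relation. In other words, $J$ is an infinitesimal generator of the associated torus action.

Suppose $X(H)=0$. Then $A(H)=0$, hence $S(H)=0$ and $J(H)=0$; this is the simplest case of the toric conservation law \cite{JRZ}. The vector fields which annihilate $H$ form a graded Lie algebra, which contains the homogeneous parts of $X$. In each degree, $\operatorname{ad}_A$ is invertible on the image of $\operatorname{ad}_S$, which is a complement to the kernel of $\operatorname{ad}_S$. So the normalizing steps can be made by flows of elements of this algebra.
\end{proof}

\begin{lemma}\label{lem:Loj}
Let $Z$ be either $\RR^n$ or the zero set of a quadratic first integral $H$. Assume that $O$ is an isolated zero of $X$ and that $Z$ contains no Lyapunov family of limit period $T$. Then there are $c,\delta>0$ and an integer $L\geq1$ such that
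\begin{equation}\label{eq:Loj}
|\phi^\tau(x)-x|\geq c|x|^L\qquad\text{for small }x\in Z\text{ and }|\tau-T|\leq\delta.
\end{equation}
In the coordinates of Lemma \ref{lem:NF}, for any $N\geq L$, there is $c>0$ such that
\begin{equation}\label{eq:norel}
|Y(x)+\lambda Jx|\geq c|x|^L\qquad\text{for small }x\in W\cap Z\text{ and all }\lambda\in\RR.
\end{equation}
\end{lemma}

\begin{proof}
By the curve selection lemma, $(O,T)$ is not in the closure of the semianalytic set $\{(x,\tau): x\in Z\setminus\{O\},\ \phi^\tau(x)=x\}$. \L ojasiewicz's inequality \cite{BM} gives \eqref{eq:Loj}. The exponent $L$ is not affected by changes of coordinates.

On $W$, the time-$\tau$ map of $J+Y$ is the time-one map of $\tau Y+(\tau-T)J$. It differs from $\phi^\tau$ by $O(|x|^{N+1})$, and it moves $x$ by at most a constant times $|\tau Y(x)+(\tau-T)Jx|$. This gives \eqref{eq:norel} for $|\lambda|\leq\lambda_0$, for some $\lambda_0>0$.

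Let $|\lambda|\geq\lambda_0$, and let $z$ be the $W_1$-component of $x$. By symmetry $Y$ is tangent to $W_0$, so the $W_1$-component of $Y(x)+\lambda Jx$ is $(\nil+\lambda J)z+O(|x||z|)$. For small $x$ its norm is at least $c'|\lambda||z|$, with $c'>0$ independent of $\lambda$. Hence $|\lambda Jx|$, and therefore $|Y(x)|$, is at most a constant times $|Y(x)+\lambda Jx|$. We conclude by the case $\lambda=0$.
\end{proof}

\subsection{Hardy fields and the transfer principle}

A \textit{\textbf{Hardy field}} is a field of germs at $t=+\infty$ of differentiable real functions which is closed under differentiation. Each of its elements has an eventually constant sign and a limit in $[-\infty,+\infty]$. We fix a maximal Hardy field $\cH$. It contains $\RR(t)$.

In an ordered field with a convex valuation ring $\cO$, write $f\preccurlyeq g$ if $f\in\cO g$, and $f\prec g$ if in addition $g\notin\cO f$. In a Hardy field we take for $\cO$ the ring of bounded germs, so these relations mean $f=O(g)$ and $f=o(g)$. A \textit{\textbf{pre-$H$-field}} is an ordered field, with a convex valuation ring and a derivation, such that
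\begin{equation}\label{eq:preH}
f\preccurlyeq1,\quad 0\neq g\prec1\qquad\Longrightarrow\qquad g'/g<0\quad\text{and}\quad f'\prec g'/g.
\end{equation}
See \cite[Section 10.5]{ADH}. Hardy fields are pre-$H$-fields, by l'H\^opital's rule. Among pre-$H$-fields there is the class of \textit{$H$-closed fields}, about which we only use the following.

\begin{theorem}[\cite{ADH,ADH2}]\label{thm:ADH}
{\rm(i)} Every pre-$H$-field embeds, as an ordered valued differential field, in an $H$-closed field. An $H$-closed field is real closed and contains an element $t$ with $t'=1$.

{\rm(ii)} The field $\cH$ is $H$-closed. Any two $H$-closed extensions of the Hardy field $\RR(t)$ satisfy the same first-order sentences, with parameters in $\RR(t)$, in the language of ordered valued differential fields.

{\rm(iii)} Every monic linear differential operator over $\cH[i]$ is a product of monic operators of order one over $\cH[i]$.
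\end{theorem}

For (i), see \cite[Sections 10.5 and 14.5]{ADH}. The first assertion of (ii) is the main result of \cite{ADH2}. The second follows from quantifier elimination \cite[Theorem 16.0.1]{ADH}, because $\RR(t)$ has only one $\Lambda\Omega$-cut \cite[Section 16.3]{ADH}. Part (iii) is stated in the introduction of \cite{ADH2}.

\subsection{The Fuller index}\label{sub:Fuller}

A \textit{periodic pair} of a vector field on a manifold $M$ is a pair $(x,\tau)$, $\tau>0$, such that $x$ is fixed by the time-$\tau$ map. Let $U\subset M\times(0,\infty)$ be open and relatively compact. To a smooth vector field without zeros, and without periodic pairs on $\partial U$, Fuller \cite{Fuller} attaches a rational number. It depends only on the germ of the field along the periodic pairs in $U$, it vanishes if there are none, and it is invariant under homotopies of such fields. Suppose that the periodic pairs in $U$ form finitely many orbits $\gamma$, traversed $m_\gamma$ times, with linearized Poincar\'e maps $P_\gamma$, and that each $1-P_\gamma^{m_\gamma}$ is invertible. Then the index is
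\begin{equation}\label{eq:Fuller}
\sum_\gamma\frac1{m_\gamma}\operatorname{sign}\det(1-P_\gamma^{m_\gamma}).
\end{equation}

\section{Systems with a circle symmetry}\label{sec:circle}

In this section we work on $W$, and ``invariant'' refers to the circle action $e^{\theta J}$.

\subsection{Radial directions}

\begin{lemma}\label{lem:radial}
Let $F$ be a finite set of non-zero invariant polynomials which contains $1$ and $|x|^2$. There are non-empty convex sets $\cK(x)\subset W$, defined for small $x\neq0$, with the following properties.

{\rm(i)} The graph of $\cK$ over each small sphere is compact and invariant.

{\rm(ii)} If $a\in F$ and $a(x)=0$, then $da(x)$ vanishes on $\cK(x)$.

{\rm(iii)} Let $f=a/b$ with $a,b\in F$, and let $x_k\to0$, $b(x_k)\neq0$, $v_k\in\cK(x_k)$. If $f(x_k)$ is bounded, then so is $df(x_k)v_k$. If $0\neq f(x_k)\to0$, then $df(x_k)v_k/f(x_k)\to-\infty$.

In particular, $\langle x,v\rangle<0$ for all small $x\neq0$ and all $v\in\cK(x)$.
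\end{lemma}

\begin{proof}
Apply resolution of singularities to the product of the elements of $F$ and of their non-zero differences. We get finitely many analytic maps $\pi:Q\to W$, defined near a closed cube $Q$ with coordinates $s_i$, whose images cover a neighborhood of $0$. On each cube, every $a\circ\pi$ with $a\in F$ is a monomial times a nowhere vanishing analytic function. Moreover, these monomials are totally ordered by divisibility; see \cite[Theorem 4.4 and Lemma 4.7]{BM}.

Put $r=|\pi(s)|$ and consider on $Q\setminus\pi^{-1}(0)$ the bounded continuous vector field
\[
\zeta=-\sum_i\frac{s_i}{|s_i|+r}\,\frac{\partial}{\partial s_i}.
\]
If $u$ is analytic and nowhere zero on $Q$, then
\begin{equation}\label{eq:zeta}
\zeta(s^\alpha u)=s^\alpha u\Big(-\sum_i\frac{\alpha_i}{|s_i|+r}+O(1)\Big).
\end{equation}
Let $\cK(x)$ be the convex hull of all the vectors $e^{\theta J}d\pi(s)\zeta(s)$, where $\pi$ is one of our maps and $e^{\theta J}\pi(s)=x$. Then (i) is clear, and (ii) follows from \eqref{eq:zeta}.

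The conclusions of (iii) are preserved by convex combinations, and $f$ is invariant. So, passing to subsequences, we may assume that $x_k=\pi(s^{(k)})$ and $v_k=d\pi\,\zeta(s^{(k)})$ for a single map $\pi$. We have $f\circ\pi=s^\alpha u$, where either all $\alpha_i\geq0$ or all $\alpha_i\leq0$.

In the first case $f\circ\pi$ is analytic on $Q$, so $\zeta(f\circ\pi)$ is bounded. In the second case $1/(f\circ\pi)$ is analytic on $Q$, so $\zeta(f\circ\pi)=O((f\circ\pi)^2)$. This proves the first assertion. If $f(x_k)\to0$, we are in the first case, and $\min\{|s_i^{(k)}|:\alpha_i>0\}\to0$. Since also $r\to0$, the second assertion follows from \eqref{eq:zeta}. The last statement is the case $f=|x|^2$.
\end{proof}

\subsection{Asymptotic solutions in a rotating frame}

Let $Y$ be an invariant polynomial vector field on $W$ with $Y(0)=0$. Let $C$ be either $W$ or the zero set of a non-degenerate invariant quadratic form $H$ on $W$ with $Y(H)=0$. Put $\Lambda_\rho=C\cap\{|x|=\rho\}$.

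A smooth invariant vector field $V$ along $\Lambda_\rho$, tangent to $C$, is called \textit{\textbf{admissible}} if $V(x)\notin\RR Jx$ at every point. It is called \textit{\textbf{outward}} if $\langle V(x),x\rangle>0$ at every point. Outward fields are admissible, and they form a convex set.

\begin{proposition}\label{prop:alt}
Assume that $\operatorname{dist}(Y(x),\RR Jx)\geq c|x|^L$ for small $x\in C$. Then at least one of the following holds.

{\rm(i)} There are $\lambda\in\cH$ and a non-zero germ of a curve $y(t)$ in $C$, with coordinates in $\cH$, such that
\[
y'=Y(y)+\lambda Jy,\qquad y(t)\to0.
\]

{\rm(ii)} For every small $\rho$ there is an outward field $\nu$ along $\Lambda_\rho$ such that the segment from $Y$ to $\nu$ consists of admissible fields.
\end{proposition}

\begin{proof}
Suppose that (ii) fails for a sequence $\rho_k\to0$. We derive (i) in four steps.

\underline{Step 1.} Let $F$ be as in Lemma \ref{lem:radial}, with $H\in F$ if $C\neq W$. Then $\cK(x)\subset T_xC$ for $x\in C\setminus\{0\}$. We claim that for large $k$ there are $x_k\in\Lambda_{\rho_k}$, $v_k\in\cK(x_k)$ and $\mu_k>0$ such that
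\begin{equation}\label{eq:parallel}
(Ya)(x_k)=\mu_k\,da(x_k)v_k\qquad\text{for every invariant polynomial }a.
\end{equation}

Fix $k$. For $\eta>0$, take a smooth partition of unity $(\psi_l)$ on $\Lambda_{\rho_k}$, with $\psi_l$ supported in the $\eta$-ball around a point $p_l\in\Lambda_{\rho_k}$, and choose $w_l\in\cK(p_l)$. Project $\sum\psi_lw_l$ orthogonally onto the tangent spaces of $C$, and average over the circle. This gives a smooth invariant field $\nu_\eta$. By Lemma \ref{lem:radial}(i) and convexity, whenever $\eta\to0$ and $x_\eta\to x$, the vectors $\nu_\eta(x_\eta)$ are bounded and their limit points lie in $\cK(x)$. In particular, $\langle\nu_\eta(x),x\rangle$ is negative and bounded away from $0$, uniformly for small $\eta$.

So $-\nu_\eta$ is outward. Since (ii) fails, there are $x_\eta\in\Lambda_{\rho_k}$ and $\mu_\eta>0$ with
\[
Y(x_\eta)-\mu_\eta\nu_\eta(x_\eta)\in\RR Jx_\eta.
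\]
Taking the inner product with $x_\eta$, we see that $\mu_\eta$ is bounded. By the hypothesis on $Y$, it is bounded away from $0$. Apply $da(x_\eta)$, which kills $Jx_\eta$, and let $\eta\to0$ along a subsequence. This proves the claim.

\underline{Step 2.} Pass to a subsequence along which each element of $F$ vanishes at all the $x_k$ or at none, and each quotient of two of them, if defined, has a limit in $[-\infty,+\infty]$. Let $\xi$ be the class of $(x_k)$ in a non-principal ultrapower of $\RR$, equipped with the valuation ring of finite elements. By \eqref{eq:parallel} and Lemma \ref{lem:radial}:
\begin{itemize}
\item $\xi$ satisfies the equation of $C$, and $0\neq|\xi|^2\prec1$;
\item if $a\in F$ and $a(\xi)=0$, then $(Ya)(\xi)=0$;
\item if $f,g$ are quotients of elements of $F$ whose denominators do not vanish at $\xi$, and if $f(\xi)\preccurlyeq1$ and $0\neq g(\xi)\prec1$, then $(Yg/g)(\xi)<0$ and $(Yf)(\xi)\prec(Yg/g)(\xi)$.
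\end{itemize}
These are first-order conditions, and they become stronger as $F$ grows. By the compactness theorem of logic, there are a real closed field $\mathcal R\supset\RR$, a convex valuation ring of $\mathcal R$ containing $\RR$, and a point $\xi$ with coordinates in $\mathcal R$ which satisfies them for all $F$ at once.

Let $K\subset\mathcal R$ be the field generated by the values $a(\xi)$ of the invariant polynomials. By the second condition, the formula $a(\xi)'=(Ya)(\xi)$ defines a derivation of $K$, which vanishes on $\RR$. By the third, $K$ is a pre-$H$-field.

\underline{Step 3.} Embed $K$ in an $H$-closed field $E$, and take $t\in E$ with $t'=1$. The element $g=|\xi|^2$ satisfies $g'/g\preccurlyeq1$, because $Y(0)=0$. If $t\preccurlyeq1$, then \eqref{eq:preH} would give $1\prec g'/g$. So $1/t\prec1$, and \eqref{eq:preH} applied to $1/t$ gives $t>0$. Thus $E$ extends the Hardy field $\RR(t)$.

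Let $a_1,\dots,a_l$ generate the algebra of invariant polynomials. The equations $a_j(y)=a_j(\xi)$ have coefficients in $K$ and a solution in $\mathcal R$. Since $\mathcal R$ and $E$ are real closed extensions of the ordered field $K$, they have a solution $y$ in $E$, by Tarski's theorem. It satisfies
\begin{equation}\label{eq:system}
y\in C,\qquad0\neq|y|^2\prec1,\qquad a_j(y)'=(Ya_j)(y)\quad(1\leq j\leq l).
\end{equation}
By Theorem \ref{thm:ADH}(ii), the system \eqref{eq:system} has a solution $y$ with coordinates in $\cH$.

\underline{Step 4.} Fix a large $t$, and put $x=y(t)$ and $e=y'(t)-Y(x)$. By \eqref{eq:system}, $da(x)e=0$ for every invariant polynomial $a$. In coordinates which diagonalize the circle action, each coordinate of $y$ is eventually zero or eventually non-zero. So the isotropy group of $y(t)$ is eventually constant, and therefore it fixes $e$.

The component $e^\perp$ of $e$ orthogonal to $Jx$ is also fixed by this group. Hence it extends to an invariant normal vector field along the orbit of $x$, and it is the gradient at $x$ of a smooth invariant function. If $e^\perp\neq0$, we approximate this function in the $C^1$ topology by a polynomial and average. This yields an invariant polynomial $a$ with $da(x)e\neq0$, a contradiction.

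So $y'-Y(y)=\lambda Jy$, with $\lambda=\langle y'-Y(y),Jy\rangle/|Jy|^2\in\cH$, or $\lambda=0$ if $Jy=0$.
\end{proof}

\section{From the normal form to the original system}\label{sec:persist}

\subsection{Linear equations over a Hardy field}

Let $r\in\cH$ be positive and tend to $0$, and suppose that $\kappa:=-r'/r\geq cr^L$. For continuous functions on $[t_0,\infty)$ put
\[
\|u\|_m=\sup_{t\geq t_0}|u(t)|\,r(t)^{-m}.
\]

\begin{lemma}\label{lem:linear}
Let $M$ be an $n\times n$ matrix over $\cH$ such that $M+M^*$ is bounded. For every real $m$ outside a finite set there is a constant $c_1$ with the following property. For all large $t_0$ there is a linear operator $G$ such that $u=Gg$ solves $u'=Mu+g$ and
\[
\|Gg\|_m\leq c_1\|g\|_{m+nL}.
\]
\end{lemma}

\begin{proof}
The differential module $(\cH[i]^n,\,d/dt-M)$ has a cyclic vector. By Theorem \ref{thm:ADH}(iii), it therefore has a complete flag of submodules. Since $\cH$ is real closed, the Gram--Schmidt process gives a unitary matrix $U$ over $\cH[i]$ whose columns are adapted to this flag. The substitution $u=Uw$ turns the equation into
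\[
w'=Bw+U^*g,\qquad B=U^*MU-U^*U',
\]
with $B$ upper triangular. As $B+B^*=U^*(M+M^*)U$, the off-diagonal entries of $B$ are bounded.

Consider a scalar equation $w'=bw+g$ with $b\in\cH[i]$. Putting $w=r^m\hat w$ we get
\[
\hat w'=(b+m\kappa)\hat w+gr^{-m}.
\]
The germ $\re b/\kappa$ has a limit in $[-\infty,+\infty]$. So, except for at most one value of $m$, the germ $\beta=\re b+m\kappa$ has constant sign and $|\beta|\geq c'\kappa$ with $c'>0$. Then $|g|r^{-m}\leq c''\|g\|_{m+L}|\beta|$. Take
\[
\hat w(t)=\int_{t_*}^t\exp\Big(\int_s^t(b+m\kappa)\Big)g(s)r(s)^{-m}\,ds,
\]
with $t_*=t_0$ if $\beta<0$ and $t_*=\infty$ if $\beta>0$. In both cases the integral of $|\beta(s)|\exp\int_s^t\beta$ between $t_*$ and $t$ has modulus at most $1$. Hence $\|w\|_m\leq c''\|g\|_{m+L}$, with $c''$ independent of $t_0$.

We solve the triangular system from the last equation to the first, with the exponents $m+(n-1)L,\dots,m+L,m$, and we put $Gg=\re(Uw)$.
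\end{proof}

\subsection{Persistence of asymptotic solutions}

\begin{proposition}\label{prop:persist}
Let $X=J+Y+R$ be as in Lemma \ref{lem:NF}, with $N\geq2nL+1$, and let $\varepsilon=\pm1$. Let $y$ be a non-zero curve in $W$ with coordinates in $\cH$, and let $\lambda\in\cH$. Assume that
\[
y'=\varepsilon Y(y)+\lambda Jy,\qquad y\to0,\qquad|y'|\geq c|y|^L.
\]
Then $\varepsilon X$ has an incoming orbit tangent to $W$.
\end{proposition}

\begin{proof}
Write $y=re$ with $r=|y|\in\cH$. By \eqref{eq:preH}, the coordinates of $e'$ are $o(r'/r)$. So $|y'|\sim-r'$, and the hypothesis of the previous subsection holds for $r$.

Let $\theta$ be a primitive of $\varepsilon-\lambda$. Since $Y$ commutes with $J$, the curve $x=e^{\theta J}(y+u)$ is an orbit of $\varepsilon X$ if and only if
\[
u'=Mu+\Phi(t,u),\qquad M=\varepsilon DY(y)+\lambda J,
\]
where
\[
\varepsilon\Phi(t,u)=Y(y+u)-Y(y)-DY(y)u+e^{-\theta J}R\big(e^{\theta J}(y+u)\big).
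\]
Because $J$ is skew-symmetric, $M+M^*$ is bounded and the maps $e^{\theta J}$ are isometries. Choose $m\in(nL,nL+1)$ outside the finite set of Lemma \ref{lem:linear}. For $|u|\leq r^m$ we have $\Phi(t,0)=O(r^{N+1})$ and $\partial_u\Phi=O(r^m)$. Hence, on the unit ball of $\|\cdot\|_m$,
\begin{align*}
\|G\Phi(\cdot,0)\|_m&\leq c_2\,r(t_0)^{N+1-m-nL},\\
\|G\Phi(\cdot,u)-G\Phi(\cdot,\tilde u)\|_m&\leq c_2\,r(t_0)^{m-nL}\|u-\tilde u\|_m,
\end{align*}
with $c_2$ independent of $t_0$. Both exponents are positive. So for large $t_0$ the map $u\mapsto G\Phi(\cdot,u)$ is a contraction of this ball. Its fixed point gives an orbit $x=e^{\theta J}y+O(r^m)$. Since $m>1$, this orbit is non-constant, tends to $O$, and is tangent to $W$.
\end{proof}

\section{Systems with an isolated equilibrium}\label{sec:isolated}

\subsection{The alternative}

The topological ingredient is the following. We take $C=W$, so that $\Lambda_\rho$ is a sphere $\Sigma$.

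\begin{lemma}\label{lem:top}
There is no piecewise linear path $V_s$, $0\leq s\leq1$, of admissible fields along $\Sigma$ with $V_0(x)=x$ and $V_1(x)=-x$.
\end{lemma}

\begin{proof}
Suppose that there is one. If $\dim W_0$ is even, the orbit space $\Sigma/S^1$ is the join of $\Sigma\cap W_0$, which has Euler characteristic $0$, with a weighted projective space of complex dimension $\frac12\dim W_1-1$. So $\chi(\Sigma/S^1)=\frac12\dim W_1\neq0$. If $\dim W_0$ is odd, we replace $W$ by $W_0$, to which all invariant fields are tangent. Then $\chi(\Sigma/S^1)=2$.

On $\Sigma\times[0,1]$ consider the invariant Lipschitz vector field
\[
\big(V_s(x)-\rho^{-2}\langle V_s(x),x\rangle x,\ \ \langle V_s(x),x\rangle\big).
\]
It points inward at $s=0$ and at $s=1$. So it induces a semiflow on the compact polyhedron $(\Sigma/S^1)\times[0,1]$, whose Euler characteristic is not zero. By the Lefschetz theorem, the time-$2^{-k}$ map has a fixed point for every $k$. These fixed sets are compact and nested, so the semiflow has a stationary point. At such a point $V_s(x)\in\RR Jx$, a contradiction.
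\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that there is no Lyapunov family of limit period $T$. Take $L$ from Lemma \ref{lem:Loj} with $Z=\RR^n$, and normalize $X$ to order $N=2nL+1$. By \eqref{eq:norel}, Proposition \ref{prop:alt} applies to both $Y$ and $-Y$, with $C=W$.

Suppose that alternative (ii) holds for both. Then on a small sphere each of $Y$ and $-Y$ can be joined to the outward field $x$ by a piecewise linear path of admissible fields. This gives such a path from $x$ through $Y$ to $-x$, contrary to Lemma \ref{lem:top}.

So alternative (i) holds for $\varepsilon Y$, for some $\varepsilon=\pm1$. By \eqref{eq:norel}, the curve $y$ satisfies $|y'|\geq c|y|^L$. Proposition \ref{prop:persist} gives an orbit of $X$ tangent to $W$, which is incoming if $\varepsilon=1$ and outgoing if $\varepsilon=-1$.
\end{proof}

\begin{remark}
Proposition \ref{prop:persist} only uses the estimates $R=O(|x|^{N+1})$ and $DR=O(|x|^N)$. So, when the Lyapunov family is missing, every smooth vector field with the same $N$-jet as $X$ has an asymptotic orbit.
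\end{remark}

\subsection{The case of a stable equilibrium}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
A stable equilibrium has no outgoing orbit. By Theorem \ref{thm:main}, it remains to exclude incoming ones. If $X$ is reversible, i.e., conjugate to $-X$ by a local diffeomorphism fixing $O$, then an incoming orbit would give an outgoing one.

Suppose that $X$ preserves $\Omega$. The measure $|\Omega|$ is invariant, locally finite, and positive on non-empty open sets. By stability, $O$ has a basis of open forward invariant neighborhoods. Let $U_0$ be a small one, and let $p\in U_0$ lie on an incoming orbit. Let $U\subset U_0$ be another one, with $p\notin\overline U$. There are a ball $B\subset U_0\setminus\overline U$ around $p$ and a time $s>0$ with $\phi^s(B)\subset U$. The sets $\phi^{ks}(B)$, $k\geq0$, are then pairwise disjoint subsets of $U_0$ with the same positive measure. This is impossible.
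\end{proof}

\section{Systems with a first integral}\label{sec:integral}

Let $X$ and $H$ be as in Theorem \ref{thm:integral}, and assume that (a) and (b) fail. Choose $\varepsilon=\pm1$ such that $\varepsilon X$ has no incoming orbit. The matrix $A$ preserves the Hessian of $H$, so its spectrum is symmetric under $\gamma\mapsto-\gamma$. By the stable manifold theorem the spectrum is purely imaginary, i.e., $S=J$.

By the Morse lemma and a linear change of coordinates, we may identify $\RR^n$ with $\CC^{n/2}$, with its standard norm, in such a way that
\[
(Jz)_k=i\omega_kz_k\quad(\omega_k>0),\qquad H=|z^+|^2-|z^-|^2,\qquad z=(z^+,z^-).
\]
The space $W$ is spanned by the coordinate axes with $T\omega_k\in2\pi\ZZ$.

Periods of small periodic orbits are bounded below \cite{Yorke}, and they can accumulate only at linear periods. Together with \eqref{eq:Loj} for $Z=\{H=0\}$, this shows that the periodic pairs of $X$ on $\{H=h\}$ which lie in a fixed small neighborhood of $(O,T)$ tend to $(O,T)$ as $h\to0$. So for small $h\neq0$ they form a compact set. We have to compute its index.

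\subsection{Periodic orbits of a normal form}

\begin{lemma}\label{lem:periodic}
For every small $\delta>0$ there are $\eta>0$ and $b>1$ with the following property. Let $V$ be a vector field which commutes with $J$ and satisfies $\|DV-\sigma\nil\|\leq\eta$ on the ball of radius $b\rho$, for some $\sigma\in[0,1]$. Let $(x,\tau)$ be a periodic pair of $J+V$ with $0<|x|\leq\rho$ and $|\tau-T|\leq\delta$. Then
\[
x\in W,\qquad V(x)\in\RR Jx,\qquad|\tau-T|<\delta.
\]
\end{lemma}

\begin{proof}
Since $J$ is invertible, $V(0)=0$. The time-$\tau$ map of $J+V$ is $e^{TJ}\circ\exp\Xi$, where $\Xi=\tau V+(\tau-T)J$. We choose $b$ so that the orbits involved stay in the ball of radius $b\rho$. There $D\Xi$ is $O(\eta)$-close to $\Xi_0=\tau\sigma\nil+(\tau-T)J$, whose eigenvalues are those of $(\tau-T)J$.

For small $\delta$, and uniformly in $\sigma$ and $\tau$, the matrix $e^{TJ}e^{\Xi_0}-1$ is invertible on $W^\perp$ and the matrix $\int_0^1e^{s\Xi_0}ds$ is invertible. Moreover, $\Xi_0$ is invertible when $|\tau-T|=\delta$.

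The time-$\tau$ map preserves $W$. So the $W^\perp$-component of the fixed point equation reads $(e^{TJ}e^{\Xi_0}-1+O(\eta))x^\perp=0$, and $x\in W$ if $\eta$ is small. Then
\[
0=\exp\Xi(x)-x=\Big(\int_0^1D(\exp s\Xi)(x)\,ds\Big)\Xi(x),
\]
whence $\Xi(x)=0$ and $V(x)\in\RR Jx$. If $|\tau-T|=\delta$, then $\Xi(x)=(\Xi_0+O(\eta))x\neq0$, a contradiction.
\end{proof}

\subsection{Computation of the index}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Take $L$ and a small $\delta$ from Lemma \ref{lem:Loj} with $Z=\{H=0\}$. Normalize $X$ to order $N=2nL+1$, keeping $H$. Put $C=W\cap\{H=0\}$, and fix a small $\rho$.

\underline{Step 1.} By \eqref{eq:norel} and Proposition \ref{prop:persist}, alternative (i) of Proposition \ref{prop:alt} cannot hold for $\varepsilon Y$. So there is an outward field $\nu$ along $\Lambda_\rho$ which is joined to $\varepsilon Y$ by a segment of admissible fields. (If $\Lambda_\rho$ is empty, this says nothing and we take $\nu=0$.) Extend $\nu$ to a smooth field on $\RR^n$ which vanishes near $O$. Project it orthogonally onto the levels of $H$, and average over the compact group $\overline{\{e^{\theta J}\}}$. These operations do not change $\nu$ along $\Lambda_\rho$.

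Choose real numbers $c_k$ such that the ratios $c_k/\omega_k$ are distinct, and define
\[
V_*(z)=\big(|z^-|^2z^+,\ |z^+|^2z^-\big)+(ic_kz_k)_k.
\]
This field commutes with $J$ and annihilates $H$. It satisfies $\langle V_*(z),z\rangle=2|z^+|^2|z^-|^2$, so it is outward along $\Lambda_\rho$. Let $V_s$ be the piecewise linear path from $\varepsilon Y$ through $\nu$ to $V_*$. Every $V_s$ commutes with $J$, annihilates $H$, and is admissible along $\Lambda_\rho$.

\underline{Step 2.} For a small $\sigma_0>0$, we deform $X$ by three consecutive homotopies:
\[
J+Y+sR\ \ (1\geq s\geq0),\qquad J+\sigma Y\ \ (1\geq\sigma\geq\sigma_0),\qquad J+\varepsilon\sigma_0V_s\ \ (0\leq s\leq1).
\]
All these fields preserve $H$, and they have no zeros with $0<|x|\leq\rho$. We claim that none of them has a periodic pair of either of the following kinds:
\[
0<|x|\leq\rho,\ \ |\tau-T|=\delta;\qquad\qquad|x|=\rho,\ \ H(x)=0,\ \ |\tau-T|\leq\delta.
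\]

In the first homotopy the flows differ from $\phi^\tau$ by $O(|x|^{N+1})$. Pairs of the first kind are excluded because $e^{(T\pm\delta)A}-1$ is invertible, and pairs of the second kind by \eqref{eq:Loj}. Lemma \ref{lem:periodic} applies to the second homotopy because $\rho$ is small, and to the third because $\sigma_0$ is small. It excludes pairs of the first kind. It also shows that a pair of the second kind would give a point of $\Lambda_\rho$ where $Y$ or some $V_s$ is not admissible. This proves the claim.

By compactness, for small $h\neq0$ no field in these homotopies has a periodic pair on the boundary of
\[
U_h=\{(x,\tau):H(x)=h,\ |x|<\rho,\ |\tau-T|<\delta\}.
\]
So $X$ and $J+\varepsilon\sigma_0V_*$ have the same Fuller index in $U_h$.

\underline{Step 3.} Let $h>0$; the case $h<0$ is symmetric. By Lemma \ref{lem:periodic}, a periodic pair $(z,\tau)$ of $J+\varepsilon\sigma_0V_*$ in $U_h$ satisfies $z\in W$ and $V_*(z)\in\RR Jz$. Hence $z^-=0$. Since the ratios $c_k/\omega_k$ are distinct, exactly one coordinate $z_k$ is non-zero.

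Conversely, each axis of $z^+$ with $T\omega_k=2\pi j$, $j\in\ZZ$, carries one circle of the level. Traversed $j$ times, this circle has period $\tau=T/(1+\varepsilon\sigma_0c_k/\omega_k)$, so it lies in $U_h$. The linearized return map over this period multiplies each other coordinate $z_l$ by $e^{i\tau(\omega_l+\varepsilon\sigma_0c_l)}$, and in addition by $e^{\varepsilon\sigma_0h\tau}$ if $z_l$ belongs to $z^-$. For small $\sigma_0$ none of these factors is $1$. The map is complex linear, so the determinant in \eqref{eq:Fuller} is positive, and the circle contributes $1/j$. There are $p_j$ such axes for each $j$. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
A stable equilibrium has no outgoing orbit. So (a) and (b) fail, and (c) holds for every linear period. Let $h>0$, and let $T_1,\dots,T_p$ be the numbers $2\pi/\omega_k$ for the coordinates of $z^+$. The index for $T=T_1$ is positive, so there is a periodic orbit.

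Let $\mathcal T$ be the finite set of linear periods not exceeding $\max_kT_k$. Consider the orbits $\gamma$ which occur in (c) for some $T\in\mathcal T$. For small $h$, the minimal period of each of them is close to some $T_\gamma\in\mathcal T$. Assume that they are non-degenerate, hence finite in number. The sign of $\det(1-P_\gamma^m)$ depends only on the parity of $m$. Call it $e_\gamma$ for odd $m$ and $e'_\gamma$ for even $m$.

Write $T'\mid T$ if $T/T'$ is an integer. Multiplying (c) by $T$ and using \eqref{eq:Fuller}, we get
\[
\sum_{T_k\mid T}T_k=\sum_{T_\gamma\mid T}e_\gamma T_\gamma+\sum_{2T_\gamma\mid T}\frac{e'_\gamma-e_\gamma}2\cdot2T_\gamma\qquad(T\in\mathcal T).
\]
By induction on $T\in\mathcal T$, it follows that
\[
\#\{k:T_k=T\}=\sum_{T_\gamma=T}e_\gamma+\sum_{2T_\gamma=T}\frac{e'_\gamma-e_\gamma}2.
\]
Now sum over $T\in\mathcal T$. The left-hand side gives $p$. On the right, each orbit contributes either $e_\gamma$ or $(e_\gamma+e'_\gamma)/2$, hence at most $1$. So there are at least $p$ orbits. The case $h<0$ is the same.
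\end{proof}

\section{Examples}\label{sec:examples}

In the first two examples we use Hamilton's equations $\dot z_k=2i\,\partial H/\partial\bar z_k$ on $\CC^2$, and we put $\mu=\frac12(|z_1|^2-|z_2|^2)$ and $g=\re(z_1z_2)$.

\begin{example}[Moser \cite{Moser}]\label{ex:Moser}
For $H=\mu+|z|^2g$ we have $\frac d{dt}\im(z_1z_2)=|z|^4+4g^2$. There are no periodic orbits, so only alternative (a) of Theorem \ref{thm:integral} holds.
\end{example}

\begin{example}
For $H=\mu(1+g)$ we have $\frac d{dt}\im(z_1z_2)=\mu|z|^2$, and $\mu$ is a first integral. Near $O$, all orbits on the zero level are periodic, and no other orbit is. So only alternative (b) holds.
\end{example}

\begin{example}\label{ex:one}
Let $B$ be a nilpotent Jordan block on $\CC^p$, and consider
\[
\dot z=iz+|z|^2Bz-\re\langle Bz,z\rangle z.
\]
The function $|z|^2$ is a first integral. On each sphere, the flow projects to a constant reparametrization of $e^{tB}$ on $\CC P^{p-1}$. So each sphere carries exactly one periodic orbit. The non-degeneracy assumption in Corollary \ref{cor:count} therefore cannot be dropped.
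\end{example}

\begin{example}
The system $\dot z=iz$, $\dot w=|z|^2$ on $\CC\times\RR$ has no non-constant periodic orbit and no asymptotic orbit. So the zero must be isolated in Theorem \ref{thm:main}.
\end{example}

\begin{example}
Theorem \ref{thm:main} is false for $C^\infty$ vector fields. The construction is a variant of Wilson's plug \cite{Wilson}. On $\CC^2\setminus\{0\}$ put
\[
s=\log|z|,\qquad u_1=\frac{|z_1|^2-|z_2|^2}{|z|^2},\qquad u_2=\frac{2\re(z_1\bar z_2)}{|z|^2},
\]
so that $u_1^2+u_2^2\leq1$. The fields $\xi_1=(iz_1,-iz_2)$ and $\xi_2=(iz_2,iz_1)$ preserve $s$, and $\xi_j$ preserves $u_j$.

Let $b_1(s)$ be smooth, $2$-periodic, equal to $1$ on $2\ZZ$ and supported within distance $1/3$ of $2\ZZ$. Put $b_2(s)=b_1(s-1)$. Let $a(s,u_1,u_2)\geq0$ be smooth, $2$-periodic in $s$, and zero exactly on the bands
\[
\{s\in2\ZZ,\ |u_1|\leq4/5\}\qquad\text{and}\qquad\{s\in2\ZZ+1,\ |u_2|\leq4/5\}.
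\]
For $c>0$, the vector field
\[
X=iz+c\,e^{-1/|z|^2}(az+b_1\xi_1+b_2\xi_2)
\]
is smooth on $\CC^2$, with linear part $iz$. The bands are invariant, and $s$ is non-decreasing along orbits.

An orbit which crosses the sphere $s=2k$ does so with $|u_1|>4/5$. It then has $|u_2|<3/5$ for $2k+\frac12\leq s\leq2k+1$, so it cannot reach $s=2k+1$, where it would enter an invariant band. Hence $O$ is stable in both directions of time, and there is no asymptotic orbit.

A periodic orbit would have to lie in a band. There the flow is linear, with frequencies $1\pm ce^{-1/|z|^2}$, and both modes are present. For all but countably many $c$, these frequencies are incommensurable on every band. Then $X$ has no non-constant periodic orbit either.
\end{example}

\end{document}
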